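\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\FM}{\Sigma_{\rm FM}}
\newcommand{\Lp}{L_{\rm per}}
\newcommand{\drm}{\mathrm{d}}
\newcommand{\euler}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
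\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Minimal conductivity and the fractional moment method]
{A minimal conductivity theorem for random lattice operators with an arbitrary single-site potential via fractional moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scaling theory predicts that a two-dimensional disordered system which is not localized has a conductivity of at least a universal constant times $e^2/h$. We prove a statement of this form for periodic and magnetic tight-binding Hamiltonians with an alloy-type potential of arbitrary sign. At every energy, either the fractional moments of the Green function decay exponentially, or the Kubo--Greenwood conductivity, averaged logarithmically over the relaxation rate, is at least $\sigma_*>0$. The constant depends only on the diameter of the support of the single-site potential. The same dichotomy holds in dimension $d$, with the $d$-th moment of the position in place of the second. It follows that in two dimensions absence of diffusion implies exponential localization at almost every energy, and that a quantum Hall plateau transition carries a non-zero longitudinal conductivity. The proof uses a necessary and sufficient finite volume criterion for the decay of fractional moments which needs no monotonicity.
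\end{abstract}

\subjclass{82B44, 60H25, 47B80, 81V70}
\keywords{Minimal conductivity, fractional moment method, finite volume criterion, alloy-type model, non-monotone, quantum Hall effect}
\maketitle

\section{Introduction}

An electron in a disordered solid may be trapped or mobile, depending on its energy. In the first case the eigenfunctions decay exponentially and the conductivity vanishes. It is natural to ask how weak the transport can be in the second case. Mott \cite{Mott} suggested that there is a minimal metallic conductivity. Thouless \cite{Thouless} argued that localization sets in as soon as the time needed to cross a sample exceeds the inverse level spacing, and Licciardello and Thouless \cite{LT} concluded that in two dimensions the minimal conductivity should be a universal multiple of $e^2/h$. In scaling theory \cite{Wegner76,AALR} this takes the following form: once the dimensionless conductance falls below a universal value, it flows to zero. Accordingly, at a critical energy the $d$-th moment of the position should grow linearly in time. For $d=2$ this means a conductivity of order $e^2/h$, as is expected at quantum Hall plateau transitions and at the mobility edge of systems with spin-orbit coupling, see \cite{EM}.

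The mathematical theory of localization rests on the multiscale analysis (MSA) of Fr\"ohlich and Spencer \cite{FS}, developed further in \cite{Spencer,DK,GK01}, and on the fractional moment method (FMM) of Aizenman and Molchanov \cite{AM,ASFH}. Both provide finite volume criteria. These contain powers of the length scale, and so they do not reach the scale-invariant threshold above. The closest result known to us is due to Germinet and Klein \cite{GK04}: outside the region of localization, moments of high order grow with a transport exponent of at least $1/(2d)$, which is half of the predicted value. Between two quantum Hall plateaux, Bellissard, van Elst and Schulz-Baldes \cite{BES} showed that a localization length diverges (see also \cite{AG}), and Germinet, Klein and Schenker \cite{GKS} obtained the exponent $1/4$ for Landau Hamiltonians. None of these results excludes a vanishing conductivity at a delocalized energy. For the standard Anderson model with uniform disorder, pure point spectrum in $d=2$ and absolutely continuous spectrum at weak disorder in $d\ge3$ have recently been announced \cite{OAI2,OAI3}. We do not use these results.

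A second limitation of the FMM is its reliance on monotone dependence on the random variables. Elgart, Tautenhahn and Veseli\'c \cite{ETV} proved a finite volume criterion for alloy-type potentials whose single-site potential changes sign, but is positive on the boundary of its support. They left open how to obtain the decay of fractional moments without a local a-priori bound, for which this condition was needed. Elgart, Shamis and Sodin \cite{ESS} removed the condition at strong disorder. For the MSA in this setting see \cite{Krueger,LPTV}.

In this paper we remove both limitations. We prove a finite volume criterion for the decay of fractional moments which is necessary and sufficient, and which holds for every finitely supported single-site potential. We then show that it is satisfied whenever the conductivity is below a universal constant. To our knowledge the resulting dichotomy is new also for independent potentials.

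Two observations drive the proof. First, fractional moments of sufficiently small order are insensitive to rare local events. This replaces the a-priori bound. Second, suppose that a cube screens solutions at the complex energy $E+\ii\eta$. Then one can pass to $E+\ii\eta/K$ at a cost which depends on $K$ but not on $\eta$. A small conductivity pays this cost, and the length scale has to grow only by a factor which is independent of $K$.

\section{Model and results}\label{sec:model}

Let $d,n\ge1$. We write $\abs{x}$ for the supremum norm of $x\in\ZZ^d$ and $\abs{x}_2$ for its Euclidean norm. For $\Gamma\subset\ZZ^d$ let $\chi_\Gamma$ be the multiplication by the indicator function, and put
\[
\norm{\varphi}_\Gamma=\norm{\chi_\Gamma\varphi},\qquad \Gamma^{+R}=\{x\in\ZZ^d:\dist(x,\Gamma)\le R\}.
\]
An operator $A$ on $\ell^2(\ZZ^d;\CC^n)$ has $n\times n$ matrix elements $A(x,y)$. We study
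\[
H=H_\omega=H_0+V_\omega,\qquad V_\omega(x)=\sum_{k\in\ZZ^d}\omega_k\,u(x-k),
\]
where $V_\omega(x)$ acts as a scalar on $\CC^n$. The following is assumed throughout.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}
\item[(A1)] The $\omega_k$ are independent and have a common bounded density $\rho$ of compact support.
\item[(A2)] The function $u:\ZZ^d\to\RR$ has finite, non-empty support $\Theta$.
\item[(A3)] $H_0$ is deterministic, bounded and selfadjoint, and $H_0(x,y)=0$ for $\abs{x-y}>r$. There is $\Lp\in\NN$ such that each translate of $H_0$ by a vector in $\Lp\ZZ^d$ is conjugate to $H_0$ by a unitary multiplication operator.
\end{enumerate}
\end{assumption}

We take $r\ge\max\{1,\diam\Theta\}$, so that the values of $V_\omega$ on two sets at distance larger than $r$ are independent.

\begin{remark}
Nothing is assumed about the sign or the mean of $u$. The choice $u=\delta_0$ gives independent potentials. The strength of the disorder is part of $\rho$. Condition (A3) covers the Laplacian, periodic backgrounds, constant magnetic fields and spin-orbit coupling.
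\end{remark}

We write $G(z)=(H-z)^{-1}$, with matrix elements $G(z;x,y)$. For finite $\Gamma$, $H_\Gamma$ is the restriction of $H$ to $\ell^2(\Gamma;\CC^n)$ and $G_\Gamma(z)$ is its resolvent. The symbol $\EE_\Gamma$ stands for the expectation with respect to $\omega_k$, $k\in\Gamma$.

\begin{definition}
An energy $E\in\RR$ belongs to the \emph{region of localization} $\FM$ if there are a complex neighbourhood $U$ of $E$ and constants $s\in(0,1)$ and $C,c\in(0,\infty)$ such that
\begin{equation}\label{eq:FM}
\EE\bigl\{\norm{G(z;x,y)}^s\bigr\}\le C\euler^{-c\abs{x-y}}\qquad\text{for all }z\in U\setminus\RR,\ x,y\in\ZZ^d.
\end{equation}
\end{definition}

The set $\FM$ is open. By Jensen's inequality the constants can be chosen uniformly on its compact subsets. To measure transport we use
\begin{equation}\label{eq:S}
\cS(E,\eta)=\frac{\eta^2}{\Lp^d}\sum_{x\in[0,\Lp)^d}\ \sum_{y\in\ZZ^d}\abs{x-y}_2^{\,d}\;\EE\bigl\{\norm{G(E+\ii\eta;x,y)}_{\rm HS}^2\bigr\}.
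\end{equation}
It is finite for $\eta>0$ by the Combes--Thomas estimate, see \cite[Chapter 10]{AW}. For $d=2$, $\cS/\pi$ is the Kubo--Greenwood conductivity $\sigma_{11}+\sigma_{22}$ at Fermi energy $E$ and relaxation parameter $\eta$, in units of $e^2/\hbar$, cf.\ \cite{FS,AG}. In every dimension $\cS$ is unchanged under a rescaling of the units of length and energy. Our main result is the following.

\begin{theorem}[Minimal conductivity]\label{thm:main}
There is a constant $\sigma_*>0$, depending only on $d$ and $\diam\Theta$, such that for every $E\in\RR$ exactly one of the following holds.
\begin{enumerate}[(i)]
\item $E\in\FM$, and $\cS(E,\eta)=O(\eta^s)$ as $\eta\downarrow0$ for some $s>0$.
\item $E\notin\FM$, and
\begin{equation}\label{eq:main}
\liminf_{\eta\downarrow0}\ \frac1{\abs{\ln\eta}}\int_\eta^1\min\{\cS(E,t),1\}\,\frac{\drm t}{t}\ \ge\ \sigma_* .
\end{equation}
\end{enumerate}
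In particular, $\limsup_{\eta\downarrow0}\cS(E,\eta)$ is either zero or at least $\sigma_*$.
\end{theorem}

The constant does not depend on $H_0$, $n$, $\rho$ or $E$. Alternative (i) has the usual consequences, although no monotonicity is available.

\begin{theorem}\label{thm:loc}
Let $J$ be an open interval whose closure is a compact subset of $\FM$. Then there are $C,c\in(0,\infty)$ such that
\[
\EE\Bigl\{\sup_g\norm{g(H)(x,y)}\Bigr\}\le C\euler^{-c\abs{x-y}}\qquad\text{for all }x,y\in\ZZ^d,
\]
the supremum being over Borel functions with $\abs{g}\le1_J$. Almost surely the spectrum of $H$ in $\FM$ is pure point, with a basis of exponentially decaying eigenfunctions.
\end{theorem}

We give two applications. The time-averaged $d$-th moment of the position is
\[
\cM(T)=\frac{2}{T\Lp^d}\int_0^\infty\euler^{-2t/T}\sum_{x\in[0,\Lp)^d}\sum_{y\in\ZZ^d}\abs{x-y}_2^{\,d}\;\EE\bigl\{\norm{\euler^{-\ii tH}(x,y)}^2_{\rm HS}\bigr\}\,\drm t .
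\]
For $d=2$ it is the mean square displacement.

\begin{corollary}[Absence of diffusion implies localization]\label{cor:transport}
With $\abs{\,\cdot\,}$ denoting Lebesgue measure,
\[
\liminf_{T\to\infty}\ \frac1{\ln T}\int_1^T\frac{\cM(t)}{t}\,\frac{\drm t}{t}\ \ge\ \frac{\sigma_*}{\pi}\,\abs{\RR\setminus\FM}.
\]
In particular, if $\cM(T)=o(T)$, then almost every energy belongs to $\FM$. If in addition $u=\delta_0$, then almost surely $H$ has a basis of exponentially decaying eigenfunctions.
\end{corollary}

For the second application let $d=2$, and let $H_0$ be periodic, possibly in the presence of a constant magnetic field. Put $P_E=1_{(-\infty,E]}(H)$. For $E\in\FM$ the Hall conductance is $\sigma_{\rm H}(E)=2\pi\ii\,\mathcal T(P_E[[X_1,P_E],[X_2,P_E]])$, where $\mathcal T$ is the trace per unit volume and $X_1,X_2$ are the position operators.

\begin{corollary}[Plateau transitions]\label{cor:hall}
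If $E_1<E_2$ belong to $\FM$ and $\sigma_{\rm H}(E_1)\ne\sigma_{\rm H}(E_2)$, then \eqref{eq:main} holds at some $E\in(E_1,E_2)$.
\end{corollary}

This applies, for instance, if $H_0$ has two spectral gaps with different Chern numbers and the disorder is too weak to close them.

Theorem \ref{thm:main} relies on a finite volume criterion, which we formulate in terms of solutions. A function $\varphi:\ZZ^d\to\CC^n$ is a \emph{$z$-solution in $B$} if $(H-z)\varphi=0$ at all sites of $B$. No boundary condition is imposed. For finite sets $A\subset B$ let $\tau_z(A,B)\in[0,1]$ be the smallest number such that
\[
\norm{\varphi}_A\le\tau_z(A,B)\,\norm{\varphi}_B\qquad\text{for all $z$-solutions $\varphi$ in $B$.}
\]
This number depends only on $z$ and on the values of $V_\omega$ in $B$. The dependence is semi-algebraic, hence measurable. For $L\in\NN$ the \emph{$L$-cells} are the cubes $Q=Li+[0,L)^d$, $i\in\ZZ^d$. We call $i$ the index of $Q$ and put $\tau_z(Q)=\tau_z(Q,Q^{+L})$.

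\begin{theorem}[Finite volume criterion]\label{thm:crit}
There are $p_0>0$ depending only on $d$, $b<\infty$ depending only on $d$ and $\diam\Theta$, and $L_*<\infty$ independent of $E$, such that $E\in\FM$ if and only if for some $L\ge L_*$
\begin{equation}\label{eq:crit}
\PP\{\tau_E(Q)>L^{-b}\}\le p_0\qquad\text{for all $L$-cells }Q.
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item With $\Lambda=Q^{+(L-r)}$ one has
\[
\tau_E(Q)\le\norm{H_0}\,\norm{\chi_QG_\Lambda(E)\chi_{\Lambda\setminus Q^{+(L-2r)}}}.
\]
Thus \eqref{eq:crit} follows from the customary initial length scale estimates, for example in a Lifshitz tail regime. In contrast to \cite{ETV} there is no sign condition on $u$. On the other hand, we obtain decay only for the operator on the whole lattice, and not for all its restrictions.
\item Let $u=\delta_0$. Then $\eta\sum_y\EE\{\norm{G(E+\ii\eta;x,y)}_{\rm HS}^2\}\le\pi n\norm{\rho}_\infty$ by spectral averaging \cite[Chapter 4]{AW}. Hence, by H\"older's inequality, the energy-resolved moment of order $p\ge d$ at time $T=1/\eta$ is at least a constant times $(T\cS(E,1/T))^{p/d}$. So outside $\FM$ the transport exponent $1/d$ is reached on a set of times of positive logarithmic density. This is the value predicted at a mobility edge. It was known to be a lower bound in the presence of absolutely continuous spectrum \cite{Guarneri,Last}.
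\item Our value of $\sigma_*$ is explicit but very small. We do not prove that $\cS(E,\eta)$ converges as $\eta\downarrow0$ in case (ii), nor that it is bounded below for every small $\eta$.
\end{enumerate}
\end{remark}

The paper is arranged as follows. Section \ref{sec:aver} contains the two estimates in which the density $\rho$ is used. In Section \ref{sec:crit} we prove Theorem \ref{thm:crit}, and in Section \ref{sec:descent} we deduce Theorem \ref{thm:main}. Theorem \ref{thm:loc} and the corollaries are proved in Section \ref{sec:loc}. The letters $C$ and $c$ denote positive constants which may depend on the model and may change from line to line.

\section{Averaging without monotonicity}\label{sec:aver}

In this section we prove a Wegner estimate and a comparison between fractional moments of different orders. Both use only that $u(\cdot-k)$ has rank $\nu:=n\abs{\Theta}$. The two tools needed in the proofs are stated afterwards.

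Wegner estimates with a polynomial volume factor for arbitrary $u$ were obtained in \cite{LPTV} for densities of bounded variation. We include a short proof under (A1).

\begin{lemma}[Wegner estimate]\label{lem:wegner}
There is $\kappa$, depending only on $d$ and $\diam\Theta$, such that for all cubes $B$ of side $L$, all $E\in\RR$ and $\epsilon>0$
\[
\PP\{\dist(E,\sigma(H_B))\le\epsilon\}\le CL^\kappa\epsilon .
\]
\end{lemma}

\begin{proof}
Let $z=E+\ii\epsilon$ and $D=\det(H_B-z)$. Then $D\neq0$, and $D$ is a polynomial of degree at most $\nu$ in each $\omega_k$. Put $f(j)=\tr G_B(z;j,j)$ for $j\in B$ and $f(j)=0$ otherwise. Then
\[
\frac{\partial_{\omega_k}D}{D}=\sum_ju(j-k)f(j),
\]
and this vanishes for all but $CL^d$ values of $k$.

Suppose that $\dist(E,\sigma(H_B))\le\epsilon$. Then $\im\sum_jf(j)\ge1/(2\epsilon)$, so that $\norm{f}_2\ge L^{-d/2}/(2\epsilon)$. By Lemma \ref{lem:inv} there is a $k$ with
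\[
\abs{\partial_{\omega_k}D/D}\ge t:=cL^{-\kappa_0-d}/\epsilon .
\]
For given $k$ and fixed values of the other variables, this forces $\omega_k$ to lie within $\nu/t$ of one of the at most $\nu$ zeros of $D$. That has probability at most $2\nu^2\norm{\rho}_\infty/t$. Summing over $k$ gives the claim with $\kappa=\kappa_0+2d$.
\end{proof}

Since $\norm{G_B(z)}\le1/\dist(\re z,\sigma(H_B))$, the lemma shows that
\begin{equation}\label{eq:wegner}
\PP\{\norm{G_B(z)}\ge t\}\le CL^\kappa/t\qquad\text{for all }z\in\CC,\ t>0 .
\end{equation}

Reverse H\"older inequalities for the Green function were used in \cite{ESS}, building on the decoupling lemma of \cite{AM}. We need a version whose constant does not grow with the number of variables.

\begin{lemma}[Comparison of fractional moments]\label{lem:holder}
There is $c_0>0$ with the following property. Let $\Gamma,A\subset\ZZ^d$ be finite and non-empty, $z\in\CC\setminus\RR$, $\psi\in\ell^2(\ZZ^d;\CC^n)$ and $F=\norm{G(z)\psi}_A$. Then for $0<s\le c_0/\abs{\Gamma}$
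\[
\EE_\Gamma\{F^{2s}\}\le4\bigl(\EE_\Gamma\{F^s\}\bigr)^2 .
\]
\end{lemma}

\begin{proof}
Let $W=\sum_{k\in\Gamma}\omega_ku(\cdot-k)$, $G^0=(H-W-z)^{-1}$ and $D=\det(1+G^0W)$. Then $D\ne0$, and for every vector $\phi$
\[
D\,\langle\phi,G(z)\psi\rangle=\det\bigl(1+G^0W+\langle\phi,\cdot\rangle G^0\psi\bigr)-D .
\]
Hence $F=\norm{P}/\abs{D}$, where $D$ and the vector $P$ are polynomials of degree at most $\nu$ in each $\omega_k$, $k\in\Gamma$. We may assume $P\not\equiv0$.

In the notation of Lemma \ref{lem:poly} put $X=F\,[D]/[P]$. That lemma gives $\EE_\Gamma\{X^{\pm t}\}\le C^{\abs{\Gamma}}$ with $t=1/(2\nu)$. For $2s\le t$, Jensen's inequality yields
\[
\EE_\Gamma\{X^{2s}\}\le C^{2s\abs{\Gamma}/t},\qquad\EE_\Gamma\{X^s\}\ge C^{-s\abs{\Gamma}/t}.
\]
It remains to choose $c_0\le t/2$ such that $C^{4c_0/t}\le4$.
\end{proof}

We turn to the tools. For a polynomial $P$ with coefficients in a Hilbert space, let $[P]$ be the largest norm of a coefficient.

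\begin{lemma}\label{lem:poly}
Let $\mu$ be a compactly supported probability measure on $\CC$ with $\sup_\zeta\int\abs{w-\zeta}^{-1/2}\mu(\drm w)<\infty$. Let $m\in\NN$ and $t=1/(2m)$. There is $C=C(\mu,m)$ such that every polynomial $P\not\equiv0$ in $N$ variables, of degree at most $m$ in each, satisfies
\[
\sup_{(\supp\mu)^N}\norm{P}\le C^N[P],\qquad\int\norm{P}^{-t}\,\drm\mu^{\otimes N}\le C^N[P]^{-t}.
\]
\end{lemma}

\begin{proof}
The first bound is obvious. For the second we project onto the direction of a largest coefficient, so we may assume that $P$ is scalar.

Let $p(w)=a\prod_i(w-\zeta_i)$ be a polynomial of degree at most $m$ in one variable. Each of its coefficients is bounded by $\abs{a}\prod_i(1+\abs{\zeta_i})$. The assumptions on $\mu$ give $\int\abs{w-\zeta}^{-1/2}\mu(\drm w)\le C(1+\abs{\zeta})^{-1/2}$. By H\"older's inequality, $\int\abs{p}^{-t}\drm\mu\le C\abs{c}^{-t}$ for every coefficient $c$ of $p$. We apply this to one variable after the other, each time retaining the power which occurs in a fixed monomial with largest coefficient.
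\end{proof}

\begin{lemma}\label{lem:inv}
There is $\kappa_0$, depending only on $d$ and $\diam\Theta$, such that every $f:\ZZ^d\to\CC$ supported in a cube of side $L$ satisfies
\[
\norm{f}_2\le CL^{\kappa_0}\norm{g}_2,\qquad\text{where }g(k)=\sum_ju(j-k)f(j).
\]
\end{lemma}

\begin{proof}
We pass to Fourier series on the torus, with normalized measure. Then $\abs{\hat g}=\abs{\hat u}\,\abs{\hat f}$. Up to a unimodular factor, $\hat u$ is a polynomial in $d$ variables on the unit circle, of degree at most $m=\max\{1,\diam\Theta\}$ in each. By Lemma \ref{lem:poly}, the set $\{\abs{\hat u}<\beta\}$ has measure at most $C\beta^{1/(2m)}$. Since $\abs{\hat f}^2\le L^d\norm{f}_2^2$, we obtain
\[
\norm{f}_2^2\le\beta^{-2}\norm{g}_2^2+C\beta^{1/(2m)}L^d\norm{f}_2^2 .
\]
The choice $\beta=cL^{-2md}$ proves the lemma with $\kappa_0=2md$.
\end{proof}

\section{Decay of fractional moments from the finite volume criterion}\label{sec:crit}

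In this section we prove Theorem \ref{thm:crit}. We fix
\[
\gamma=3^{d/2},\qquad M=16,\qquad N_0=(3M)^{2d},
\]
and begin with some properties of $\tau_z$. Note that $\tau_z(A,B)$ does not increase when $B$ is enlarged.

\begin{lemma}\label{lem:tau}
\begin{enumerate}[(a)]
\item If $A$ is a finite union of $L$-cells $Q$ with $\tau_z(Q)\le\theta$, then $\tau_z(A,A^{+L})\le\gamma\theta$.
\item If $z'\notin\sigma(H_B)$, then $\tau_z(A,B)\le\tau_{z'}(A,B)+2\abs{z-z'}\,\norm{G_B(z')}$.
\item If $Q$ is an $L$-cell, $L\ge2r$ and $z\notin\RR$, then
\[
\tau_z(Q)\le\norm{H-z}\,\norm{\chi_QG(z)\chi_{Q^{+L}\setminus Q^{+(L-2r)}}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), sum $\norm{\varphi}_Q^2\le\theta^2\norm{\varphi}^2_{Q^{+L}}$ over the cells. Each site is counted at most $3^d$ times.

For (b), let $\varphi$ be a $z$-solution in $B$ and put $\beta=\abs{z-z'}\norm{G_B(z')}$. Then $\varphi'=\varphi-(z-z')G_B(z')\chi_B\varphi$ is a $z'$-solution in $B$, and $\norm{\varphi-\varphi'}_B\le\beta\norm{\varphi}_B$. Hence $\norm{\varphi}_A\le(\tau_{z'}(A,B)(1+\beta)+\beta)\norm{\varphi}_B$, and $\tau_{z'}\le1$ gives the claim.

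For (c), let $\varphi$ be a $z$-solution in $Q^{+L}$. The function $h=(H-z)\chi_{Q^{+(L-r)}}\varphi$ is supported in $Q^{+L}\setminus Q^{+(L-2r)}$, and $\chi_Q\varphi=\chi_QG(z)h$.
\end{proof}

The next lemma is the familiar induction step of the fixed energy MSA \cite{Spencer,DK,GK01}. We state it in $\ell^2$-norms, so that no power of $L$ appears.

\begin{lemma}\label{lem:step}
Let $L\ge r$, $z\in\CC$, $\theta>0$ and $T\ge1$ with $2\gamma T\theta^{1/2}\le1$. Let $\bQ$ be an $ML$-cell and $\mathbf B=\bQ^{+ML}$. Assume the following two statements.
\begin{enumerate}[(i)]
\item The indices of any two $L$-cells $Q\subset\mathbf B$ with $\tau_z(Q)>\theta$ are at distance at most $3$.
\item If $Z=Q^{+3L}$ for an $L$-cell $Q$ and $Z^{+L}\subset\mathbf B$, then every $z$-solution in $Z^{+L}$ satisfies $\norm{\varphi}_Z\le T\norm{\varphi}_{Z^{+L}\setminus Z}$.
\end{enumerate}
Then $\tau_z(\bQ)\le\theta^2$. Moreover, if $\PP\{\tau_z(Q)>\theta\}\le q$ for all $L$-cells, then (i) fails with probability at most $N_0q^2$.
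\end{lemma}

\begin{proof}
By (i), all $L$-cells in $\mathbf B$ with $\tau_z>\theta$ lie in one cube $Z=Q^{+3L}$. If there is no such cell, we take $Z=\emptyset$. Let $\varphi$ be a $z$-solution in $\mathbf B$ and put $D_t=\bQ^{+tL}$ for $0\le t\le M$. Let $t<M$.

If $Z\cap D_t=\emptyset$, Lemma \ref{lem:tau}(a) gives $\norm{\varphi}_{D_t}\le\gamma\theta\norm{\varphi}_{D_{t+1}}$. If $Z^{+L}\subset D_t$, then by (ii) and Lemma \ref{lem:tau}(a)
\[
\norm{\varphi}_{D_t}\le2T\norm{\varphi}_{D_t\setminus Z}\le2T\gamma\theta\norm{\varphi}_{D_{t+1}} .
\]
In both cases $\norm{\varphi}_{D_t}\le\theta^{1/2}\norm{\varphi}_{D_{t+1}}$. At most seven values of $t$ belong to neither case, and for these we use $\norm{\varphi}_{D_t}\le\norm{\varphi}_{D_{t+1}}$. At least four values remain, so $\norm{\varphi}_{D_0}\le\theta^2\norm{\varphi}_{D_M}$.

If two indices are at distance at least $4$, the corresponding values of $\tau_z$ are independent. There are at most $N_0$ pairs of cells in $\mathbf B$. This proves the last assertion.
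\end{proof}

The passage to fractional moments is the place where earlier proofs need an a-priori bound. We use Lemma \ref{lem:holder} instead, to absorb the contribution of the exceptional configurations.

\begin{proposition}\label{prop:FM}
Let $A=2d(d+1)+2$. There is $\ell_*$ such that the following holds. Suppose that for some $\ell\ge\ell_*$ and some $U\subset\CC$
\[
\PP\{\tau_z(Q)>\ell^{-A}\}\le\ell^{-A}\qquad\text{for all $z\in U$ and all $\ell$-cells $Q$.}
\]
Then \eqref{eq:FM} holds on $U\setminus\RR$ with $s=\ell^{-d-1}$.
\end{proposition}

\begin{proof}
Put $N=\ell^{d+1}=1/s$ and $\theta=\ell^{-A}$. Fix $z\in U\setminus\RR$ and a unit vector $\psi$ supported at a site $y$. Let $f=G(z)\psi$, and put
\[
\Phi(Q)=\EE\{\norm{f}_Q^s\}\le\abs{\im z}^{-s}
\]
for each $\ell$-cell $Q$. Call a cell bad if $\tau_z>\theta$. Fix $Q$ and let $B=Q^{+N\ell}$. This cube consists of at most $(3N)^d$ cells.

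Suppose first that no cell in $B$ is bad. Applying Lemma \ref{lem:tau}(a) $N$ times, we get $\tau_z(Q,B)\le(\gamma\theta)^N\le1$. If $y\notin B$, then $f$ is a $z$-solution in $B$. If $y\in B$, then $f-G_B(z)\psi$ is one. Since $sN=1$, we obtain in both cases
\begin{equation}\label{eq:good}
\norm{f}_Q^s\le2\cdot1_{\{y\in B\}}\norm{G_B(z)}^s+\gamma\theta\sum_{Q'\subset B}\norm{f}_{Q'}^s .
\end{equation}

Next, the event that a given cell $Q'$ is bad depends only on the variables in a set $\Gamma$ with $\abs{\Gamma}\le\abs{\Theta}(3\ell)^d$. For large $\ell$ we have $s\le c_0/\abs{\Gamma}$. The Cauchy--Schwarz inequality and Lemma \ref{lem:holder} give
\[
\EE_\Gamma\bigl\{\norm{f}_Q^s1_{\{Q'\text{ bad}\}}\bigr\}\le2\ell^{-A/2}\,\EE_\Gamma\bigl\{\norm{f}_Q^s\bigr\}.
\]
We integrate over the remaining variables and sum over $Q'\subset B$. Thus the configurations with a bad cell contribute at most $2(3N)^d\ell^{-A/2}\Phi(Q)\le\Phi(Q)/2$ to $\Phi(Q)$, provided $\ell$ is large. Together with \eqref{eq:good}, \eqref{eq:wegner} and $2\gamma\theta(3N)^d\le1/2$ this yields
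\[
\Phi(Q)\le C_\ell\,1_{\{y\in B\}}+\frac12\max_{Q'\subset B}\Phi(Q'),
\]
with $C_\ell$ independent of $z$, $y$ and $Q$.

As $\Phi$ is bounded, taking the supremum over $Q$ shows that $\Phi\le2C_\ell$. Iterating the inequality then gives a factor $1/2$ for each step of length $N\ell$ between $Q$ and $y$. Letting $\psi(y)$ run through a basis of $\CC^n$ we obtain \eqref{eq:FM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Put $p_0=1/(4N_0)$ and $b=2\kappa+4$. Assume \eqref{eq:crit} for some $L\ge\max\{M,r\}$. For $j\ge0$ let
\[
L_j=M^jL,\qquad\theta_j=L^{-b2^j},\qquad T_j=(2\gamma)^{-1}\theta_j^{-1/2},
\]
and let $q_j$ be the supremum of $\PP\{\tau_E(Q)>\theta_j\}$ over the $L_j$-cells. For large $L$ we have $T_j\ge1$.

An $E$-solution in $Z$ satisfies $\chi_Z\varphi=-G_Z(E)\chi_ZH_0\chi_{Z^{+r}\setminus Z}\varphi$. So hypothesis (ii) of Lemma \ref{lem:step} holds if $\norm{H_0}\norm{G_Z(E)}\le T_j$ for all cubes $Z$ occurring there. By \eqref{eq:wegner} and $L_j\le L^{2^j}$,
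\[
q_{j+1}\le N_0q_j^2+CL_j^\kappa\theta_j^{1/2}\le N_0q_j^2+CL^{-2^{j+1}} .
\]
If $L\ge L_*$ with $L_*$ large, induction gives $q_j\le2^{-2^j}/(2N_0)$. Hence $q_j$ and $\theta_j$ decay faster than any power of $L_j$.

Choose $\ell=L_j\ge\ell_*$ with $q_j,\theta_j\le\ell^{-A}/2$. By Lemma \ref{lem:tau}(b) and \eqref{eq:wegner}, the hypothesis of Proposition \ref{prop:FM} holds in a small disc $U$ around $E$. Thus $E\in\FM$.

Conversely, let $E$ range over a compact subset of $\FM$, let $L$ be large and put $z=E+\ii\euler^{-L}$. Lemma \ref{lem:tau}(c), \eqref{eq:FM} and Markov's inequality give $\PP\{\tau_z(Q)>\euler^{-cL}\}\le C\euler^{-cL}$. By Lemma \ref{lem:tau}(b) and \eqref{eq:wegner}, after decreasing $c$,
\begin{equation}\label{eq:nec}
\PP\{\tau_E(Q)>\euler^{-cL}\}\le C\euler^{-cL}
\end{equation}
for all $L$-cells, uniformly in $E$. This implies \eqref{eq:crit} for large $L$.
\end{proof}

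\section{The minimal conductivity through a descent to the real axis}\label{sec:descent}

In this section we prove Theorem \ref{thm:main}. Far from the real axis, $\tau_z$ is small by the Combes--Thomas estimate. We approach the axis in steps, in each of which $\im z$ is divided by a constant $K$. The following deterministic lemma describes one step. Its constants depend neither on $\eta$ nor on the size of the sets.

\begin{lemma}\label{lem:descent}
Let $K>1$, $\eta>0$, $z=E+\ii K\eta$ and $z'=E+\ii\eta$. Let $A\subset B'\subset B$ be finite sets and $\tau=\tau_z(B',B)$. Then every $z'$-solution $\varphi$ in $B$ has the following properties.
\begin{enumerate}[(a)]
\item If $\tau\le1/(4K)$, then $\norm{\varphi}_B\le4K\norm{\varphi}_{B\setminus B'}$.
\item $\norm{\varphi}_A\le2K\bigl(\tau+\eta\,\norm{\chi_AG(z')\chi_{\ZZ^d\setminus B'}}\bigr)\norm{\varphi}_B$.
\end{enumerate}
\end{lemma}

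\begin{proof}
Put $R=(z'-z)G(z)$ and $f=(1-R)\chi_B\varphi$. We have $\norm{R}\le1-1/K$, so $\norm{f}\le2\norm{\varphi}_B$. On $B$ we have $(H-z)\varphi=(z'-z)\varphi=(H-z)R\chi_B\varphi$. Therefore $\varphi-R\chi_B\varphi$ is a $z$-solution in $B$. It agrees with $f$ on $B$, and hence
\begin{equation}\label{eq:fsmall}
\norm{f}_{B'}\le2\tau\norm{\varphi}_B .
\end{equation}

To prove (a) we estimate
\[
\frac1K\norm{\varphi}_B^2\le\re\langle\chi_B\varphi,f\rangle\le2\tau\norm{\varphi}_B^2+2\norm{\varphi}_{B\setminus B'}\norm{\varphi}_B ,
\]
and use $2\tau\le1/(2K)$.

To prove (b) note that
\[
(1-R)^{-1}=(H-z)G(z')=1+(z'-z)G(z'),
\]
and that this operator has norm at most $K$. Since $A\subset B'$,
\[
\chi_A\varphi=\chi_A(1-R)^{-1}\chi_{B'}f+(z'-z)\chi_AG(z')\chi_{\ZZ^d\setminus B'}f .
\]
Now (b) follows from \eqref{eq:fsmall} and $\abs{z'-z}\le K\eta$.
\end{proof}

Part (a) will take over the role which the Wegner estimate plays in the MSA. Part (b) is where the conductivity enters.

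We now fix the parameters. Let $b_1=b+\kappa+1$. Choose an integer $a\ge12b_1$ so large that $K=M^a$ and $\theta=(8\gamma K)^{-2}$ satisfy $\euler^{-K/32}\le\theta$. Put
\[
\theta_j=\theta^{2^j},\qquad\delta=\frac1{2N_0},\qquad p=\delta^2,\qquad\epsilon=\frac{p\,\theta^2}{2^{d+5}K^2},\qquad\alpha=\frac1{24b_1}.
\]
All these numbers depend only on $d$ and $\diam\Theta$.

Fix $E\in\RR$ and $\eta_0\in(0,1]$, and let $\eta_k=\eta_0K^{-k}$ and $z_k=E+\ii\eta_k$. We call a step $k\ge1$ \emph{insulating} if $\cS(E,\eta_k)\le\epsilon$, and \emph{conducting} otherwise. Define $m_0=0$ and
\[
m_k=\begin{cases}m_{k-1}+3&\text{if $k$ is insulating,}\\ m_{k-1}+6a&\text{if $k$ is conducting.}\end{cases}
\]

\begin{proposition}\label{prop:descent}
There is $L_0\in\NN$ such that for all $k,j\ge0$ and all cells $Q$ of side $L_0M^{m_k+j}$
\begin{equation}\label{eq:ind}
\PP\{\tau_{z_k}(Q)>\theta_j\}\le p\,\delta^j .
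\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:tau}(c) and the Combes--Thomas estimate, $\tau_{z_0}(Q)\le C\euler^{-cL}$ for all $L$-cells and almost all $\omega$, with constants depending on $z_0$. We choose a multiple $L_0\ge2r$ of $\Lp$ so large that $C\exp(-cL_0M^j)\le\theta_j$ for all $j$. This proves \eqref{eq:ind} for $k=0$.

Let $k\ge1$ and assume \eqref{eq:ind} for $k-1$ and all $j$. We apply Lemma \ref{lem:descent} with $z=z_{k-1}$ and $z'=z_k$. We first treat $j=0$. Let $Q$ be a cell of side $S=L_0M^{m_k}$.

\smallskip
\emph{The case $j=0$, $k$ insulating.} Put $B=Q^{+S}$ and $B'=Q^{+(S-S/M)}$. The cells of side $S/M=L_0M^{m_{k-1}+2}$ are covered by the induction hypothesis with $j=2$, and $B$ contains at most $N_0$ of them. By Lemma \ref{lem:tau}(a), outside an event of probability $N_0p\delta^2\le p/2$ we have
\[
2K\tau_{z_{k-1}}(B',B)\le2K\gamma\theta^4\le\theta/2 .
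\]
Let $X=\eta_k\norm{\chi_QG(z_k)\chi_{\ZZ^d\setminus B'}}$. If $x\in Q$ and $y\notin B'$, then $\abs{x-y}_2\ge S/2$. The expectations in \eqref{eq:S} are invariant under translations by $\Lp\ZZ^d$, and $S$ is a multiple of $\Lp$. Bounding the operator norm by the Hilbert--Schmidt norm, we get
\begin{equation}\label{eq:scale}
\EE\{X^2\}\le(2/S)^d\,S^d\,\cS(E,\eta_k)\le2^d\epsilon .
\end{equation}
The length $S$ has cancelled, which is the reason for the exponent $d$ in \eqref{eq:S}. By Chebyshev's inequality, $\PP\{2KX>\theta/2\}\le2^{d+4}K^2\epsilon/\theta^2=p/2$. Lemma \ref{lem:descent}(b) with $A=Q$ now gives $\tau_{z_k}(Q)\le\theta$ with probability at least $1-p$.

\smallskip
\emph{The case $j=0$, $k$ conducting.} We use cells of side $S'=S/K^3=L_0M^{m_{k-1}+3a}$. The cube $Q^{+S}$ contains $(3K^3)^d\le N_0^{3a}$ of them. Outside an event of probability $N_0^{3a}p\delta^{3a}\le p$, they all satisfy $\tau_{z_{k-1}}\le\theta$.

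In that case let $D_t=Q^{+tS'}$. For $0\le t<K^3$ we have $\tau_{z_{k-1}}(D_t,D_{t+1})\le\gamma\theta\le1/(4K)$. By Lemma \ref{lem:descent}(a), every $z_k$-solution in $Q^{+S}$ satisfies
\[
\norm{\varphi}_{D_t}^2\le\Bigl(1-\frac1{16K^2}\Bigr)\norm{\varphi}_{D_{t+1}}^2 .
\]
Multiplying these inequalities gives $\tau_{z_k}(Q)\le\euler^{-K/32}\le\theta$.

\smallskip
\emph{From $j$ to $j+1$.} We apply Lemma \ref{lem:step} at $z_k$ with $L=L_0M^{m_k+j}$, $T=4K$ and $\theta_j$ in place of $\theta$. This is allowed because $8\gamma K\theta_j^{1/2}\le1$. Hypothesis (i) fails with probability at most $N_0p^2\delta^{2j}$.

Suppose that all cells of side $L/M$ in $\mathbf B$ satisfy $\tau_{z_{k-1}}\le\theta$. Then $\tau_{z_{k-1}}(Z,Z^{+L})\le\gamma\theta\le1/(4K)$ for all cubes $Z$ in hypothesis (ii). That hypothesis then follows from Lemma \ref{lem:descent}(a). There are at most $N_0$ such cells, and their side is $L_0M^{m_{k-1}+j'}$ with $j'\ge j+2$. So (ii) fails with probability at most $N_0p\delta^{j+2}$.

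Altogether, for every $ML$-cell $\bQ$,
\[
\PP\{\tau_{z_k}(\bQ)>\theta_{j+1}\}\le N_0p^2\delta^{2j}+N_0p\delta^{j+2}\le2N_0p\delta^{j+2}=p\delta^{j+1}.\qedhere
\]
\end{proof}

An insulating step reduces $\eta$ by the factor $M^a$ and increases the length scale only by $M^3$. If most steps are insulating, $\eta$ therefore becomes smaller than a high negative power of the length. At that point the Wegner estimate takes us to the real axis.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E\in\FM$. For small $\eta$ we have
\[
\norm{G(E+\ii\eta;x,y)}_{\rm HS}^2\le n\,\eta^{s-2}\norm{G(E+\ii\eta;x,y)}^s ,
\]
so \eqref{eq:FM} gives $\cS(E,\eta)\le C\eta^s$. This is (i).

Now let $E\notin\FM$. Denote by $n_k(\eta_0)$ the number of conducting steps among $1,\dots,k$. We claim that
\begin{equation}\label{eq:density}
\liminf_{k\to\infty}\frac{n_k(\eta_0)}{k}\ge\alpha\qquad\text{for every }\eta_0\in(0,1].
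\end{equation}
Otherwise there are arbitrarily large $k$ with $n_k(\eta_0)\le\alpha k$. For these
\[
3k\le m_k\le3k+6a\alpha k\le\frac{ak}{2b_1}.
\]
Put $j=\lceil\log_2k\rceil$ and $L=L_0M^{m_k+j}$. Since $M^j$ grows only polynomially in $k$, we have $L\le K^{k/b_1}$ for large $k$. Hence both $\eta_k$ and $\theta_j$ are at most $K^{-k}\le L^{-b_1}$.

Let $Q$ be an $L$-cell. By Proposition \ref{prop:descent} and \eqref{eq:wegner}, with probability at least $1-p\delta^j-CL^{-1/2}$ we have $\tau_{z_k}(Q)\le L^{-b_1}$ and $\norm{G_{Q^{+L}}(z_k)}\le L^{\kappa+1/2}$. Then Lemma \ref{lem:tau}(b) gives
\[
\tau_E(Q)\le L^{-b_1}+2L^{-b_1+\kappa+1/2}\le3L^{-b-1/2}.
\]
For large $k$ this implies \eqref{eq:crit} with $L\ge L_*$. Thus $E\in\FM$, a contradiction, and \eqref{eq:density} is proved.

Finally, let $K^{-k-2}<\eta\le K^{-k-1}$. Splitting the range of integration at the powers of $K$, we obtain
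\[
\frac1{\abs{\ln\eta}}\int_\eta^1\min\{\cS(E,t),1\}\frac{\drm t}{t}\ge\frac{\epsilon}{(k+2)\ln K}\int_{1/K}^1n_k(\eta_0)\frac{\drm\eta_0}{\eta_0}.
\]
Fatou's lemma and \eqref{eq:density} yield \eqref{eq:main} with $\sigma_*=\epsilon\alpha$.
\end{proof}

\section{Exponential localization and application to transport}\label{sec:loc}

In this section we prove Theorem \ref{thm:loc} and the two corollaries. The passage from one energy to all energies by comparing two distant cubes follows \cite[Section 5]{ETV}. The subsequent bound on eigenfunction correlators is in the spirit of \cite{GK01,ESS}.

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Let $J'$ be a slightly larger interval on which \eqref{eq:nec} holds. We may assume that $\abs{x-y}$ is large. Put $L=\lfloor\abs{x-y}/5\rfloor$ and $\beta=\euler^{-cL/4}$, with $c$ from \eqref{eq:nec}. Let $Q_1\ni x$ and $Q_2\ni y$ be $L$-cells and $B_i=Q_i^{+L}$. The operators $H_{B_1}$ and $H_{B_2}$ are independent.

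By \eqref{eq:nec}, Fubini's theorem and Markov's inequality, the sets $\{E\in J':\tau_E(Q_i)>\beta^4\}$ have measure less than $\beta^2$, except with probability $C\beta^2$. By independence and Lemma \ref{lem:wegner}, the spectra of $H_{B_1}$ and $H_{B_2}$ are at distance at least $4\beta$, except with probability $CL^{d+\kappa}\beta$.

Consider $\omega$ outside these exceptional events, and let $E\in J$. For one $i\in\{1,2\}$ we have $\dist(E,\sigma(H_{B_i}))\ge2\beta$. There is $E'$ with $\abs{E-E'}\le\beta^2$ and $\tau_{E'}(Q_i)\le\beta^4$. Since $\norm{G_{B_i}(E')}\le1/\beta$, Lemma \ref{lem:tau}(b) gives $\tau_E(Q_i)\le3\beta$.

Now let $\Lambda\supset B_1\cup B_2$ be finite. By what we have just shown, every eigenfunction $\psi$ of $H_\Lambda$ with eigenvalue in $J$ satisfies
\[
\norm{\psi(x)}\,\norm{\psi(y)}\le3\beta\norm{\psi}_{B_1}\norm{\psi}_{B_2}.
\]
We sum over an orthonormal basis of eigenfunctions and use the Cauchy--Schwarz inequality. For $\abs{g}\le1_J$ this gives $\norm{g(H_\Lambda)(x,y)}\le3\beta n(3L)^d$. Letting $\Lambda\uparrow\ZZ^d$, we get the same bound for $g(H)$ when $g$ is continuous. It extends to Borel functions by regularity of the spectral measures. On the exceptional events we use $\norm{g(H)}\le1$. This proves the first assertion.

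Consequently, almost surely $\sup_g\norm{g(H)(x,y)}$ decays exponentially in $x$ for each $y$. By the RAGE theorem \cite[Chapter 2]{AW}, the spectrum in $J$ is pure point. Taking $g=1_{\{E\}}$, we see that the columns of each eigenprojection decay exponentially, and they span the eigenspace. Countably many intervals $J$ cover $\FM$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:transport}]
From $G(z)=\ii\int_0^\infty\euler^{-\ii t(H-z)}\drm t$ for $\im z>0$ and Plancherel's theorem we get
\[
\int_\RR\cS(E,1/T)\,\drm E=\pi\,\cM(T)/T .
\]
The inequality follows by integrating \eqref{eq:main} over $\RR\setminus\FM$ and using Fatou's lemma. If $u=\delta_0$, the averaged spectral measures are absolutely continuous \cite[Chapter 4]{AW}. Then a fixed Lebesgue null set almost surely has zero spectral projection, and the last claim follows from Theorem \ref{thm:loc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hall}]
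By Theorem \ref{thm:main} it suffices to show that $\sigma_{\rm H}$ is constant on every compact interval $I\subset\FM$. We use the argument of \cite{BES,AG}.

Let $E\in I$. By \eqref{eq:FM}, $\eta G(E+\ii\eta;x,x)\to0$ in probability as $\eta\downarrow0$. So $E$ is almost surely not an eigenvalue. Write $P_E$ as the integral of the resolvent over a rectangle which crosses the real axis at $E$ and below the spectrum. Near $E$ we use the integrable bound
\[
\EE\{\norm{G(z;x,y)}\}\le\abs{\im z}^{s-1}\,\EE\{\norm{G(z;x,y)}^s\},
\]
and elsewhere the Combes--Thomas estimate. This gives $\EE\{\norm{P_E(x,y)}\}\le C\euler^{-c\abs{x-y}}$ uniformly in $E\in I$. As $\norm{P_E}\le1$, the same bound holds for all higher moments.

The index theorem of \cite{BES} (see \cite[Chapter 6]{PSB} for $n>1$) states that $\sigma_{\rm H}(E)$ is an integer if $\sum_y\abs{x-y}^2\,\EE\{\norm{P_E(x,y)}^2\}<\infty$ for all $x$. This applies to all $E\in I$. On the other hand, $\sigma_{\rm H}(E)$ is a series of expectations of products of three matrix elements of $P_E$, with polynomial weights. By H\"older's inequality the series converges uniformly on $I$. Each term is continuous in $E$, since no fixed energy is an eigenvalue with positive probability. Thus $\sigma_{\rm H}$ is continuous and integer valued on $I$, and so it is constant.
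\end{proof}

\end{document}
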